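\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[margin=3cm,footskip=1cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools}

\DeclareMathOperator*{\eliminf}{ess\,liminf}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclarePairedDelimiter\inp\langle\rangle
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\e}{{\rm e}}\renewcommand{\i}{{\rm i}}\renewcommand{\d}{{\rm d}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\bX}{\mathbf X}\newcommand{\bS}{\mathbf S}
\newcommand{\vA}{\mathcal A}\newcommand{\vC}{\mathcal C}\newcommand{\vD}{\mathcal D}
\newcommand{\vE}{\mathcal E}\newcommand{\vH}{\mathcal H}\newcommand{\vK}{\mathcal K}
\newcommand{\vT}{\mathcal T}
\newcommand{\loc}{{\rm loc}}\newcommand{\lr}{{\rm lr}}
\newcommand{\sr}{{\rm sr}}\newcommand{\si}{{\rm si}}
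\newcommand\Step[1]{\par\medskip\noindent\textit{#1}.\enspace}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{cond}[thm]{Condition}
\numberwithin{equation}{section}

\title[Rellich's theorem on spheres]{Rellich's theorem on spheres for $N$-body Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider generalized $N$-body Schr\"odinger operators with singular potentials and hard cores at a non-threshold energy. We prove that a solution near infinity is either square integrable or has Cauchy data bounded below on almost every large sphere. No growth condition is imposed, and the pair potentials need only an integrable majorant, which is optimal. We also show that the averaged mass of a solution has a limit, and that up to bound states the delta function of the Hamiltonian produces all generalized eigenfunctions in the Besov space $B^*$. The last result answers a question of Ito and Skibsted.
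\end{abstract}

\maketitle

\section{Introduction and results}

Let $\Theta\subset\R^d$, $d\ge2$, be a bounded open set, possibly empty, which models the extent of nuclei fixed at $R_1,\dots,R_K$. A system of $N$ charged particles moving outside the nuclei has the Hamiltonian
\begin{equation}\label{eq:atom}
H=\sum_{j=1}^N\Big(-\frac1{2m_j}\Delta_{x_j}+\sum_{k=1}^K\frac{q_jq^k}{|x_j-R_k|}\Big)+\sum_{i<j}\frac{q_iq_j}{|x_i-x_j|}
\end{equation}
on $\vH=L^2(\Omega)$, $\Omega=(\R^d\setminus\overline\Theta)^N$, with the Dirichlet boundary condition. We use the norm $|x|^2=\sum m_j|x_j|^2$, extend functions by zero outside $\Omega$, and write $1_t$ for the indicator function of $\{|x|<t\}$. The Besov spaces $B$ and $B^*$ are given by the norms
\[
\|f\|_B=\|1_1f\|+\sum_{k\ge1}2^{k/2}\|(1_{2^k}-1_{2^{k-1}})f\|,\qquad
\|\phi\|_{B^*}=\sup_{t\ge1}t^{-1/2}\|1_t\phi\|,
\]
and $B_0^*\subset B^*$ is defined by $t^{-1}\|1_t\phi\|^2\to0$. The size of the Cauchy data of $\phi$ on a sphere is
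\[
S_\phi(R)=\int_{|x|=R}\big(|\partial_r\phi|^2+|\phi|^2\big)\,\d\sigma ,
\]
which is defined for almost every $R$ if $\phi$ is locally in $H^1$. For the model \eqref{eq:atom} our results give the following.

\begin{proposition}\label{prop:atom}
Let $E\in\R$ not be a threshold of \eqref{eq:atom}, and let $\phi\notin\vH$ solve $(H-E)\phi=0$ with the Dirichlet boundary condition. Then
\[
\eliminf_{R\to\infty}S_\phi(R)>0,\quad\text{and}\quad
\lim_{t\to\infty}t^{-1}\|1_t\phi\|^2\ \text{ exists in }(0,\infty].
\]
If $E$ is not an eigenvalue, this limit is finite if and only if $\phi=\delta(H-E)f$ for some $f\in B$.
\end{proposition}

For one particle, statements of this kind go back to Rellich \cite{Re}, Kato \cite{Ka} and Agmon--H\"ormander \cite{AH,Ho}. For many particles, Agmon \cite{Ag} and Uchiyama \cite{Uc} obtained growth estimates at positive energies for homogeneous potentials. At general non-threshold energies Isozaki \cite{Is} proved, for smooth potentials, that solutions in $\inp x^{1/2-\epsilon}L^2$ are square integrable. Ito and Skibsted \cite{IS2} enlarged this space to $B_0^*$ and admitted singularities and hard cores. The strongest earlier version we know is that of Adachi, Itakura, Ito and Skibsted \cite[Theorem 1.4]{AIIS}. It applies to solutions near infinity, requires little smoothness and includes exponential decay. It still assumes $\phi\in B_0^*$, and a power decay of the pair potentials.

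Ito and Skibsted also raised in \cite{IS2} the question whether $\Ran\delta(H-E)$ exhausts the generalized eigenfunctions in $B^*$. For models without hard cores Skibsted proved this at the so-called stationary complete energies, see \cite{Sk1} and \cite[Theorem 3.2]{Sk2}. For decay exponents above $\sqrt3-1$ almost every energy is of this kind. All energies other than thresholds and eigenvalues are of this kind if in addition there are only three particles \cite{Sk2}, or if the potentials are of short range \cite{Sk3}.

We go beyond these results in three respects.
\begin{enumerate}
\item The hypothesis $\phi\in B_0^*$ is replaced by $\eliminf S_\phi=0$, with no a priori bound on $\phi$. Power decay of the potentials is replaced by an integrability condition which cannot be relaxed.
\item The averaged mass $t^{-1}\|1_t\phi\|^2$ converges, and so does its angular distribution when the limit is finite.
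\item The question of \cite{IS2} has an affirmative answer at every non-threshold energy, for every $N$ and for the whole class of potentials.
\end{enumerate}
We do not resolve the solutions into scattering channels. In particular we do not prove the conjecture of \cite{Sk1} on stationary completeness for long-range potentials.

\subsection{Generalized $N$-body models}

The geometric setting is that of \cite{IS1,IS2}. Let $\bX\ne\{0\}$ be a finite dimensional real inner product space with unit sphere $\bS$. Let $\{\bX_a\}_{a\in\vA}$ be a finite family of distinct subspaces which is closed under intersection and contains $\bX_{a_{\min}}=\bX$ and $\bX_{a_{\max}}=\{0\}$. Put $\bX^a=\bX_a^\perp$, and write $x=x^a+x_a$ and $\nabla=\nabla^a+\nabla_a$ accordingly. We write $b\subset a$ if $\bX^b\subset\bX^a$, and define $a\vee b$ by $\bX_{a\vee b}=\bX_a\cap\bX_b$. For each $b\ne a_{\min}$ we are given an open set $\Omega_b\subset\bX^b$ and a real function $V_b$ on $\Omega_b$.

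\begin{cond}\label{cond}
There are $r_0\ge1$ and a non-increasing $w:[0,\infty)\to(0,\infty)$ with
\begin{equation}\label{eq:dini}
\int_0^\infty w(t)\,\d t<\infty
\end{equation}
such that for each $b\neq a_{\min}$ we have $\bX^b\setminus\Omega_b\subset\{|y|<r_0\}$ and a splitting $V_b=V_b^\lr+V_b^\sr+V_b^\si$ into real measurable functions with these properties:
\begin{enumerate}
\item $V_b^\lr\in C^1(\bX^b)$ tends to zero at infinity, and $|\nabla V_b^\lr(y)|+|V_b^\sr(y)|\le w(|y|)$.
\item $V_b^\si\in L^1_\loc(\Omega_b)$ vanishes for $|y|\ge r_0$ and defines a compact operator $H_0^1(\Omega_b)\to H_0^1(\Omega_b)^*$.
\end{enumerate}
\end{cond}

The potentials of \cite{IS2} satisfy this with $w=C\inp t^{-1-\varepsilon}$ and $V_b^\sr=0$, where $\inp t=(1+|t|^2)^{1/2}$. (In \cite{AIIS} the power decay is measured in operator norms, which allows unbounded tails. We do not treat those.) The model \eqref{eq:atom} is included: take all intersections of the subspaces $\{x_j=0\}$ and $\{x_i=x_j\}$, and $w=C\inp t^{-2}$.

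For $a\ne a_{\min}$ let
\[
\Omega^a=\{x\in\bX^a\,|\,x^b\in\Omega_b\text{ for }a_{\min}\ne b\subset a\},\qquad
H^a=-\tfrac12\Delta+\sum_{a_{\min}\ne b\subset a}V_b(x^b).
\]
The potentials are infinitesimally form bounded, so $H^a$ is self-adjoint on $L^2(\Omega^a)$ with form domain $H_0^1(\Omega^a)$. We put $H^{a_{\min}}=0$ on $\C$. For $a=a_{\max}$ we drop the index and write $H=-\frac12\Delta+V$, $\vH=L^2(\Omega)$, $\vH^1=H^1_0(\Omega)$ and $\vH^{-1}=(\vH^1)^*$. The set of thresholds is
\[
\vT=\bigcup_{a\ne a_{\max}}\sigma_{\rm pp}(H^a).
\]

\subsection{Results in the generalized framework}

Let $\vH^1_\loc$ consist of the functions $u$ with $gu\in\vH^1$ for all $g\in C_{\rm c}^\infty(\bX)$. We call $\phi\in\vH^1_\loc$ an \emph{exterior solution} at energy $E$ if $(H-E)\phi=0$ in the distributional sense on $\Omega$ outside a bounded set. Any solution given only near infinity becomes one after multiplication by a cut-off function. Our main result is the following.

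\begin{thm}\label{thm:rellich}
Suppose Condition \ref{cond} and let $E\in\R\setminus\vT$. Every exterior solution $\phi$ with $\eliminf_{R\to\infty}S_\phi(R)=0$ belongs to $\vH$. Moreover there is $C>0$ such that for all exterior solutions
\begin{equation}\label{eq:compare}
\limsup_{t\to\infty}t^{-1}\|1_t\phi\|^2\le C\eliminf_{R\to\infty}S_\phi(R)\le C^2\liminf_{t\to\infty}t^{-1}\|1_t\phi\|^2 .
\end{equation}
\end{thm}

The theorem of \cite{IS2} is the case $\phi\in B_0^*$. By the local estimate \eqref{eq:cacc} below, an exterior solution $\phi\notin\vH$ also obeys
\[
\liminf_{R\to\infty}\int_{R<|x|<R+h}|\phi|^2>0\quad\text{for every }h>0 .
\]
Appendix \ref{app:ex} shows that the theorem fails for every non-integrable $w$, that it fails at thresholds, and that neither term in $S_\phi$ can be omitted.

\begin{thm}\label{thm:limit}
Suppose Condition \ref{cond} and let $E\in\R\setminus\vT$. For every exterior solution the limit
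\[
\ell(\phi)=\lim_{t\to\infty}t^{-1}\|1_t\phi\|^2
\]
exists in $[0,\infty]$, and it vanishes if and only if $\phi\in\vH$. If it is finite, there is a finite measure $\nu_\phi$ on $\bS$ such that, with $\hat x=x/|x|$,
\[
\lim_{t\to\infty}t^{-1}\int_{|x|<t}h(\hat x)|\phi|^2\,\d x=\int_\bS h\,\d\nu_\phi\quad\text{for all }h\in C(\bS).
\]
\end{thm}

Finally let $\vE=\{\phi\in B^*\cap\vH^1_\loc\,|\,(H-E)\phi=0\}$, and let $\Pi$ be the orthogonal projection onto $\ker(H-E)\subset\vH$, possibly zero.

\begin{thm}\label{thm:range}
Suppose Condition \ref{cond} and let $E\in\R\setminus\vT$. Then $\Ran\Pi$ is a finite dimensional subspace of $B$. The weak-star limits
\[
\delta_Ef=\lim_{\epsilon\downarrow0}\pi^{-1}\big(\Im(H-E-\i\epsilon)^{-1}\big)(1-\Pi)f,\qquad f\in B,
\]
exist and define a bounded operator $\delta_E:B\to B^*$, and
\[
\vE=\Ran\Pi\oplus\delta_E(B).
\]
On $\delta_E(B)$ the function $\ell^{1/2}$ is a Hilbert space norm equivalent to the norm of $B^*$.
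\end{thm}

If $E$ is not an eigenvalue, then $\delta_E=\delta(H-E)$. Hence the three theorems imply Proposition \ref{prop:atom}.

The proofs in \cite{IS2,AIIS} use functions of a conjugate operator and require a second commutator. We prove Theorem \ref{thm:rellich} with first order multipliers, in the manner of Rellich, Kato and Morawetz, cf.\ \cite{Ka,PV}. These are local and can therefore be stopped at a sphere. We combine two of them. Graf's vector field \cite{Gr} gives strict positivity, with errors that are small but not integrable. Yafaev's vector field \cite{Ya} gives only a non-negative commutator, but its errors are integrable.

\section{Proof of Theorem \ref{thm:rellich}}\label{sec:rellich}

Inner products are linear in the second entry. We fix a non-increasing $\chi\in C^\infty(\R)$ which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$, and we put
\[
e(u)=|\nabla u|^2+|u|^2,\qquad I_u(t)=\int_{|x|<t}e(u).
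\]
We may replace $w(t)$ by the larger function $2\int_0^1sw(st)\,\d s$, which is again non-increasing and integrable. Then $t^2w(t)$ is non-decreasing, so that
\begin{equation}\label{eq:w}
w(ct)\le c^{-2}w(t)\ \text{ for }0<c\le1,\qquad \inp t^{-2}\le Cw(t).
\end{equation}
Monotonicity and \eqref{eq:dini} give $tw(t)\to0$. In integrals over $\bX$ we write $w$ for $w(|x|)$. Summing over the shells $2^{k-2}t<|x|<2^kt$, $k\ge0$, we obtain for $g\ge0$ and $t\ge1$
\begin{equation}\label{eq:dyadic}
\int_{|x|>t/4}wg\le C\Big(\int_t^\infty w(s)\,\d s\Big)\sup_{\tau\ge t}\frac1\tau\int_{|x|<\tau}g .
\end{equation}

\subsection{Multiplier estimates}

In this subsection $E$ is any real number, $u\in\vH^1_\loc$ and $f=(H-E)u\in\vH$. For real $g\in C_{\rm c}^\infty(\bX)$ we have
\begin{equation}\label{eq:energy}
\Re\inp{gu,f}=\tfrac12\int g|\nabla u|^2+\tfrac14\int\nabla g\cdot\nabla|u|^2+\inp{gu,(V-E)u}.
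\end{equation}
Using this for $g^2$, together with the form bound on $V$, we get
\begin{equation}\label{eq:cacc}
\|gu\|_{\vH^1}^2\le C\int\big((g^2+|\nabla g|^2)|u|^2+g^2|f|^2\big).
\end{equation}
The form bound also holds sphere by sphere.

\begin{lemma}\label{lem:sphere}
Given $K\ge1$ and $\kappa>0$ there is $C>0$ with the following property. Let $0\le\beta\in C_{\rm c}^\infty(\bX)$ be radial and vanish for $|x|\le4r_0$. Let $j$ be smooth near $\supp\beta$, with $K^{-1}\le j\le K$ and $|\nabla j|\le K$ on $\supp\beta$. Then
\[
|\inp{\beta ju,Vu}|\le\int\beta\big(\kappa|\nabla u|^2+C|u|^2\big).
\]
\end{lemma}

\begin{proof}
It suffices to treat $u\in C_{\rm c}^\infty(\Omega)$ and one term $V_b^\si$ with $k=\dim\bX_b\ge1$. For $|x^b|<2r_0$ and $r=|x|\ge4r_0$ write $x=y+(r^2-|y|^2)^{1/2}\omega$, with $y\in\bX^b$ and $\omega\in\bS\cap\bX_b$. Then $|\nabla_yu|\le2|\nabla u|$ and
\[
\d x=r^{k-1}J\,\d y\,\d r\,\d\omega,\qquad J=(1-|y|^2/r^2)^{(k-2)/2}.
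\]
For fixed $(r,\omega)$ apply the infinitesimal form bound of $V_b^\si$ to the function $y\mapsto\chi(|y|/r_0)(jJ)^{1/2}u$. The factor in front of $u$ and its $y$-gradient are uniformly bounded, and $J$ is bounded below. Now integrate against $\beta r^{k-1}\d r\,\d\omega$.
\end{proof}

We call $R$ \emph{good} if $R>5r_0$ and $R$ is a Lebesgue point of $S_u$. For such $R$ we use the radial cut-off $\beta=\chi(1+(|x|-R)/h)$. Its radial derivative $\beta'\le0$ obeys
\begin{equation}\label{eq:good}
\int|\beta'|\big(|\partial_ru|^2+|u|^2\big)\to S_u(R)\quad\text{as }h\downarrow0 .
\end{equation}
Take $g=\beta$ in \eqref{eq:energy}, and split $\beta=\chi_0^2+(\beta-\chi_0^2)$ with $\chi_0=\chi(|x|/r_0-3)$. The ordinary form bound applies to the first part and Lemma \ref{lem:sphere} to the second. This gives a constant $C_1$, depending only on $H$ and $E$, such that for good $R$
\begin{equation}\label{eq:C1}
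I_u(R)\le C_1\big(\|1_Ru\|^2+\|f\|^2+S_u(R)\big).
\end{equation}

A smooth real vector field $Y$ on $\bX$ is called \emph{admissible} if its derivatives of positive order are bounded and, for each $b\ne a_{\min}$, its component $Y^b$ vanishes for $|x^b|\le r_0$. We put $D_Y=Y\cdot\nabla+\frac12\dv Y$ and let $Y'$ be the symmetric part of the Jacobian matrix of $Y$. The commutator $[H,D_Y]$ is formally given by
\begin{align*}
c_Y(v,u)&=\int\big(\overline{\nabla v}\cdot Y'\nabla u+r_Y(v,u)\big),\\
r_Y(v,u)&=\tfrac14\nabla\dv Y\cdot\nabla(\bar vu)+\sum_b\big(V_b^\sr\dv(Y^b\bar vu)-(Y^b\cdot\nabla V_b^\lr)\bar vu\big).
\end{align*}
Only $Y^b$ enters the term with $V_b^\sr$, because $\dv(Y_b\bar vu)$ integrates to zero in $x_b$. We abbreviate $r_Y(u)=r_Y(u,u)$.

To make this rigorous, let $Y$ be admissible and bounded, with flow $\Phi_s$. The flow leaves each plane $\{x^b=y\}$ with $|y|\le r_0$ invariant. Hence it preserves $\Omega$ and the functions $V_b^\si(x^b)$. The unitary group
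\[
U_su=\e^{sD_Y}u=(\det D\Phi_s)^{1/2}\,u\circ\Phi_s
\]
preserves $C_{\rm c}^\infty(\Omega)$ and is strongly continuous on $\vH^1$. For test functions $v_1,v_2$ an integration by parts shows that the $\tau$-derivative of $\inp{U_\tau v_1,HU_\tau v_2}$ is $c_Y(U_\tau v_1,U_\tau v_2)$; the singular terms are constant in $\tau$. By density
\begin{equation}\label{eq:flow}
\inp{v_1,(H-E)U_sv_2}-\inp{U_{-s}v_1,(H-E)v_2}=\int_0^sc_Y(U_{\tau-s}v_1,U_\tau v_2)\,\d\tau
\end{equation}
for $v_1,v_2\in\vH^1$. Since the flow has bounded speed, \eqref{eq:flow} extends to $v_2\in\vH^1_\loc$ if $v_1$ has bounded support. If $Y$ has compact support, we take for $v_1=v_2\in\vD(H)$ a cut-off of $u$ and differentiate at $s=0$. The result is
\begin{equation}\label{eq:virial}
c_Y(u,u)=2\Re\inp{f,D_Yu}.
\end{equation}

\begin{lemma}\label{lem:rellich}
Let $R$ be good. Let $Z$ be admissible, and suppose $|Z|+|\nabla Z|\le K$ and $\hat x\cdot Z\ge K^{-1}$ near the sphere $|x|=R$. Then, with $C$ depending only on $K$, $H$ and $E$,
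\[
\int_{|x|<R}\big(\overline{\nabla u}\cdot Z'\nabla u+r_Z(u)\big)\le2\int_{|x|<R}|f|\,|D_Zu|+CS_u(R).
\]
\end{lemma}

\begin{proof}
Use \eqref{eq:virial} with $Y=\beta Z$, and \eqref{eq:energy} with $g=\beta'\,\hat x\cdot Z$. We have $\dv Y=\beta\dv Z+g$ and $D_Y=\beta D_Z+g/2$. The terms containing $\nabla g$ cancel, and we are left with
\begin{align*}
&\int\beta\big(\overline{\nabla u}\cdot Z'\nabla u+r_Z(u)\big)-2\Re\inp{f,\beta D_Zu}\\
&\quad=\tfrac12\int g|\nabla u|^2+\inp{gu,(V-E)u}
-\int\beta'\Big(\Re\big(\overline{\partial_ru}\,D_Zu\big)+\sum_bV_b^\sr\,\hat x\cdot Z^b|u|^2\Big).
\end{align*}
For small $h$ the first term on the right is at most $-(2K)^{-1}\int|\beta'||\nabla u|^2$. By Lemma \ref{lem:sphere} and the Cauchy--Schwarz inequality, the other terms add up to at most
\[
(2K)^{-1}\int|\beta'||\nabla u|^2+C\int|\beta'|\big(|\partial_ru|^2+|u|^2\big).
\]
Let $h\downarrow0$ and use \eqref{eq:good}.
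\end{proof}

\subsection{Two convex functions}

The next two lemmas are versions of known constructions. Since Condition \ref{cond} is weaker than the usual assumptions, we prove them in Appendix \ref{app:convex}. Let $d(E)=\dist(E,\vT)$, and let $W''$ denote the Hessian of $W$.

\begin{lemma}\label{lem:graf}
For each $\kappa>0$ there is a smooth convex function $W$ on $\bX$ such that $W-\frac12|x|^2$ is bounded with all its derivatives, $\nabla W$ is admissible, and $|r_{\nabla W}(u)|\le\kappa e(u)$. In addition, if $d(E)>0$ there are $C,L>0$ such that
\begin{equation}\label{eq:mourre}
d(E)\|v\|^2\le\inp{\nabla v,W''\nabla v}+C\|(H-E)v\|^2+C\|1_Lv\|^2,\qquad v\in\vD(H).
\end{equation}
\end{lemma}

Let $\vC$ be the algebra of real $h\in C^\infty(\bX\setminus\{0\})$ which are homogeneous of degree $0$ and satisfy $\nabla^ah=0$ on $\bX_a\setminus\{0\}$ for all $a$.

\begin{lemma}\label{lem:yafaev}
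The algebra $\vC$ is dense in $C(\bS;\R)$. Let $h\in\vC$ and $n=|x|(1+\tau h)$ with $|\tau|$ sufficiently small. For each $\eta\in(0,1]$ there is a convex function $m$, homogeneous of degree $1$ and smooth away from $0$, such that for some $c>0$
\[
n\le m\le(1+\eta)n,\qquad \nabla^bm(x)=0\ \text{ whenever }|x^b|<c|x|.
\]
\end{lemma}

From now on we assume $d(E)>0$, and we fix $W$ and $L$ corresponding to
\begin{equation}\label{eq:kappa}
\kappa=d(E)/(4C_1).
\end{equation}

\begin{lemma}\label{lem:hardy}
There is $C>0$ such that for all $v\in\vD(H)$ and $\lambda\in\R$
\begin{equation}\label{eq:hardy1}
\|v\|_{\vH^1}^2\le C\Big(\int\inp x|(H-\lambda)v|\,e(v)^{1/2}+\|(H-E)v\|^2+\|1_Lv\|^2\Big).
\end{equation}
If $v\in\vH^1$ and $(H-E)v$ is supported in $\{|x|\le t\}$, $t\ge1$, then
\begin{equation}\label{eq:hardy2}
\|v\|_{\vH^1}\le Ct\|(H-E)v\|_{\vH^{-1}}+C\|1_Lv\|.
\end{equation}
\end{lemma}

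\begin{proof}
For $v\in\vD(H)$ the function $S_v$ is integrable, so $RS_v(R)\to0$ along a sequence of good radii. Apply Lemma \ref{lem:rellich} at the energy $\lambda$ with $Z=\nabla W/R$, multiply by $R$ and pass to the limit along this sequence. We get
\[
\inp{\nabla v,W''\nabla v}\le\kappa\|v\|_{\vH^1}^2+C\int\inp x|(H-\lambda)v|\,e(v)^{1/2},
\]
with $C$ independent of $\lambda$. Likewise \eqref{eq:C1} gives $\|v\|^2_{\vH^1}\le C_1(\|v\|^2+\|(H-E)v\|^2)$. Now \eqref{eq:hardy1} follows from \eqref{eq:mourre} and \eqref{eq:kappa}.

For \eqref{eq:hardy2} let $g=(H-E)v$ and $v_1=(H+\Lambda)^{-1}g$, with $\Lambda$ large and fixed. Then $\|v_1\|_{\vH^1}\le C\|g\|_{\vH^{-1}}$. If $\vartheta$ is real, smooth and bounded, with $|\nabla\vartheta|\le1$ and $\vartheta=1$ for $|x|\le2t$, then
\[
\inp{\vartheta v_1,(H+\Lambda)\vartheta v_1}=\Re\inp{v_1,g}+\tfrac12\|v_1\nabla\vartheta\|^2\le C\|g\|_{\vH^{-1}}^2 .
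\]
Letting $\vartheta$ increase to a function comparable with $1+|x|/t$ gives $\|\inp xv_1\|\le Ct\|g\|_{\vH^{-1}}$. Since $(H-E)(v-v_1)=(\Lambda+E)v_1$, we conclude by applying \eqref{eq:hardy1} with $\lambda=E$ to $v-v_1\in\vD(H)$.
\end{proof}

By \eqref{eq:hardy1}, eigenfunctions with eigenvalues close to $E$ obey $\|v\|_{\vH^1}\le C\|1_Lv\|$. As $1_L:\vH^1\to\vH$ is compact, any orthonormal family of them is finite. Thus $\Ran\Pi$ is finite dimensional and $\sigma_{\rm pp}(H)\cup\overline\vT$ is closed. Applying this to the sub-Hamiltonians, we see by induction that $\vT$ is closed. So the assumption $d(E)>0$ just means $E\notin\vT$.

\subsection{The main estimate}

\begin{proposition}\label{prop:main}
There are $C,R_0>0$ such that the following holds. Let $u\in\vH^1_\loc$ and $f=(H-E)u\in\vH$, let $R\ge R_0$ be good, and let $1\le t\le R$. Then $I_u(t)\le CtA(t)$, where
\[
A(t)=t^{-1}\big(\|1_Lu\|^2+\|f\|^2\big)+\int_{|x|<R}\min\{1,\inp x/t\}\,|f|\,e(u)^{1/2}+S_u(R).
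\]
\end{proposition}

\begin{proof}
We drop $u$ from $e(u)$, $I_u$ and $S_u$. Note that $A(t)$ is non-increasing and $tA(t)$ is non-decreasing. Fix $m$ as in Lemma \ref{lem:yafaev} with $|x|\le m\le2|x|$. Euler's identity gives $\hat x\cdot\nabla m=m/|x|\in[1,2]$.

\Step{Step I} We estimate $\nabla m\cdot\nabla u$. Let $\psi$ be smooth and non-decreasing, zero on $(-\infty,\frac12]$, constant on $[3,\infty)$, and with $\psi'\ge1$ on $[\frac34,2]$. The field $Z=\psi(m/t)\nabla m$ is supported in $\{|x|\ge t/4\}$ and is admissible for $t\ge t_0$, if $t_0$ is large. By convexity
\[
Z'\ge t^{-1}\psi'(m/t)\,\nabla m\otimes\nabla m .
\]
We have $|\partial^\alpha Z|\le C_\alpha|x|^{-|\alpha|}$, and $Z^b=0$ for $|x^b|<c|x|$. Hence $|r_Z(u)|\le Cwe$ by \eqref{eq:w}. For $t_0\le t\le R$, Lemma \ref{lem:rellich} applies with a fixed $K$ and yields
\begin{equation}\label{eq:radial}
\frac1t\int_{\{3t/4\le m\le2t,\ |x|<R\}}|\nabla m\cdot\nabla u|^2\le CS(R)+C\int_{t/4<|x|<R}\big(|f|e^{1/2}+we\big).
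\end{equation}

\Step{Step II} We treat $t=R$. Let $\Sigma=\{R-3<|x|<R\}$ and $Q=\int_\Sigma|u|^2$. Integrate the divergence of $\beta\cdot(|x|-R+3)_+|u|^2\nabla m$ and let $h\downarrow0$. Since $\Delta m\ge0$, this gives
\[
Q\le6S(R)+6Q^{1/2}\Big(\int_\Sigma|\nabla m\cdot\nabla u|^2\Big)^{1/2}.
\]
For $R\ge12$ we have $3R/4\le m\le2R$ on $\Sigma$. So \eqref{eq:radial} with $t=R$ implies
\begin{equation}\label{eq:layer}
Q\le CRA(R)+CRw(R)I(R).
\end{equation}
Next, Lemma \ref{lem:rellich} with $Z=\nabla W/R$ gives for large $R$
\[
\int_{|x|<R}\overline{\nabla u}\cdot W''\nabla u\le\kappa I(R)+CRA(R).
\]
Put $v=\chi(|x|-R+3)u\in\vD(H)$. Since $W''\ge0$,
\[
\inp{\nabla v,W''\nabla v}\le2\int_{|x|<R}\overline{\nabla u}\cdot W''\nabla u+CQ .
\]
The cut-off varies only in $R-2\le|x|\le R-1$, so \eqref{eq:cacc} gives $\|(H-E)v\|^2\le C(\|f\|^2+Q)$. Also $\|1_Ru\|^2\le\|v\|^2+Q$. Hence \eqref{eq:mourre} implies
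\[
d(E)\|1_Ru\|^2\le2\kappa I(R)+CRA(R)+CQ .
\]
Combining this with \eqref{eq:C1}, \eqref{eq:kappa} and \eqref{eq:layer} we obtain
\[
I(R)\le\big(\tfrac12+CRw(R)\big)I(R)+CRA(R).
\]
As $Rw(R)\to0$, we conclude that $I(R)\le CRA(R)$ if $R_0$ is large. By monotonicity the assertion follows for $R/4\le t\le R$.

\Step{Step III} Let $t_0\le t\le R/4$ and $v=\chi(m/2t)u$. Then $v=u$ for $|x|\le t$, $v=0$ for $|x|\ge4t$, and $e(v)\le Ce$. The function $(H-E)v-\chi(m/2t)f$ is supported in $\{2t\le m\le4t\}$, where it is bounded by $Ct^{-1}|\nabla m\cdot\nabla u|+Ct^{-2}|u|$. So \eqref{eq:hardy1} with $\lambda=E$ and the Cauchy--Schwarz inequality give
\[
I(t)\le\|v\|^2_{\vH^1}\le CtA(t)+C\int_{2t\le m\le4t}\big(|\nabla m\cdot\nabla u|^2+t^{-2}|u|^2\big).
\]
Put $P(t)=\sup_{t\le\tau\le R}I(\tau)/\tau$, which is finite. We use \eqref{eq:radial} at $2t$, and then \eqref{eq:dyadic} with $g=1_Re$, to get
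\[
\frac{I(t)}t\le CA(t)+C\int_{t/4<|x|<R}we\le CA(t)+CP(t)\int_t^\infty w(s)\,\d s .
\]
By Step II the resulting bound on $I(t)/t$ also holds for $R/4\le t\le R$. The bound is non-increasing in $t$, so it holds with $P(t)$ on the left. Enlarge $t_0$ and $R_0\ge t_0$ so that $C\int_{t_0}^\infty w\le\frac12$. Then $P(t)\le2CA(t)$ for $t\ge t_0$. For $1\le t\le t_0$ we use $I(t)\le I(t_0)$ and $A(t_0)\le A(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rellich}]
After changing $\phi$ on a bounded set by a cut-off, we may assume that $f=(H-E)\phi$ is in $\vH$ and has bounded support. Let $R\to\infty$ in Proposition \ref{prop:main}, along good radii which realize the essential lower limit. We obtain
\[
I_\phi(t)\le C_\phi+Ct\,\eliminf_{R\to\infty}S_\phi(R),\qquad t\ge1,
\]
with $C_\phi<\infty$ and with $C$ independent of $\phi$. This proves the first assertion and the first inequality in \eqref{eq:compare}. The second inequality follows from $\int_0^tS_\phi\le I_\phi(t)\le C(\|1_{t+1}\phi\|^2+\|f\|^2)$, see \eqref{eq:cacc}.
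\end{proof}

\section{Proof of Theorem \ref{thm:limit}}\label{sec:limit}

The conserved quantity is the flux, and not the mass. We recover the mass from the flux between the solution and its translates along $\nabla m$.

Let $m$ be any of the functions in Lemma \ref{lem:yafaev}, and let $Y=(1-\chi(m/t_0))\nabla m$ with $t_0$ large and fixed. This field is bounded and admissible, $Y'\ge0$, and $|\partial^\alpha Y|\le C_\alpha\inp x^{-|\alpha|}$. Let $M=-\i D_Y$ be the self-adjoint generator of $U_s=\e^{\i sM}$, and put
\[
q(v,u)=\int\overline{\nabla v}\cdot Y'\nabla u,\qquad\|u\|_w^2=\int we(u),\qquad[u]^2=q(u,u)+\|u\|_w^2 .
\]
For $s$ in a bounded set we have $\Phi_s(x)-x=O(1)$, $D\Phi_s-1=O(\inp x^{-1})$ and $D^2\Phi_s=O(\inp x^{-2})$. Consequently
\[
|U_{-s}\nabla U_su-\nabla u|\le C\inp x^{-1}e(u)^{1/2},\qquad Y'\circ\Phi_{-s}-Y'=O(\inp x^{-2}).
\]
Using $Y'=O(\inp x^{-1})$, \eqref{eq:w} and $|r_Y(v,u)|\le Cw\,e(v)^{1/2}e(u)^{1/2}$, we find for such $s$
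\begin{equation}\label{eq:inv}
\begin{gathered}
|c_Y(v,u)-q(v,u)|+|q(U_sv,U_su)-q(v,u)|\le C\|v\|_w\|u\|_w,\\
\|U_su\|_w\le C\|u\|_w,\qquad[U_su]\le C[u].
\end{gathered}
\end{equation}
We also need Green's formula. Let $\theta\in C_{\rm c}^\infty((0,\infty))$ be real, and put $\zeta_t=\int_{m/t}^\infty\theta(s)\,\d s$. For $u,v\in B^*\cap\vH^1_\loc$ and large $t$,
\begin{equation}\label{eq:green}
\begin{split}
\inp{\zeta_tv,(H-E)u}-\inp{(H-E)v,\zeta_tu}&=\tfrac12\int\nabla\zeta_t\cdot(\bar v\nabla u-u\overline{\nabla v})\\
&=-\i t^{-1}\inp{v,\theta(m/t)Mu}+O\big(t^{-1}\|u\|_{B^*}\|v\|_{B^*}\big).
\end{split}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
By \eqref{eq:compare}, either $t^{-1}\|1_t\phi\|^2\to\infty$ or $\phi\in B^*$. Theorem \ref{thm:rellich} also shows that the limit is zero precisely if $\phi\in\vH$. So it remains to construct $\nu_\phi$ for $\phi\in B^*$. As before, we may assume that $f=(H-E)\phi\in\vH$ has bounded support.

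\Step{Step I} We show that $U_s\phi$ is almost a solution. By \eqref{eq:cacc} we have $e(\phi)^{1/2}\in B^*$, so $\|\phi\|_w<\infty$ by \eqref{eq:dyadic}. Apply Lemma \ref{lem:rellich} with $Z=Y$, along good radii on which $S_\phi$ is bounded. This shows that $[\phi]<\infty$. Hence $\phi^t=(1-\chi(4|x|/t))\phi$ obeys $[\phi^t]\to0$ as $t\to\infty$.

Let $v\in\vH^1$ have bounded support in $\{|x|\ge t\}$, and use \eqref{eq:flow} with $v_1=v$ and $v_2=\phi$. For large $t$ the term with $f$ vanishes, and on the right we may replace $\phi$ by $\phi^t$. By \eqref{eq:inv},
\begin{equation}\label{eq:almost}
|\inp{v,(H-E)U_s\phi}|\le o(1)\,[v]\quad\text{as }t\to\infty,
\end{equation}
uniformly in such $v$ and in $s$ from a bounded set.

\Step{Step II} We show that there is a number $\ell_m$ such that
\begin{equation}\label{eq:ellm}
\lim_{t\to\infty}t^{-1}\int\theta(m/t)|\phi|^2=\ell_m\int_0^\infty\theta\qquad\text{for all }\theta\in C_{\rm c}^\infty((0,\infty)).
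\end{equation}
By linearity we may assume that $\theta$ is real with integral $1$. Put
\[
p_t(s)=t^{-1}\inp{\phi,\theta(m/t)U_s\phi}.
\]
The derivative $p_t'(s)=\i t^{-1}\inp{\phi,\theta(m/t)MU_s\phi}$ is bounded for large $t$, locally uniformly in $s$. By \eqref{eq:green},
\[
p_t'(s)=\inp{f,U_s\phi}-\inp{\zeta_t\phi,(H-E)U_s\phi}+O(t^{-1}).
\]
Compare two choices $(\theta,t)$ and $(\tilde\theta,\tilde t)$. The function $g=\zeta_t-\tilde\zeta_{\tilde t}$ has bounded support in $\{|x|\ge c\min(t,\tilde t)\}$, and $|g|+\inp x|\nabla g|\le C$. Thus $[g\phi]\le C$, and \eqref{eq:almost} shows that $p_t'(s)$ converges as $t\to\infty$, to a limit which does not depend on $\theta$. For $T\ge1$ we write
\begin{equation}\label{eq:taylor}
p_t(0)=\frac1T\int_0^Tp_t(s)\,\d s-\int_0^T(1-s/T)\,p_t'(s)\,\d s .
\end{equation}
By dominated convergence the last term has a limit as $t\to\infty$, which again does not depend on $\theta$.

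To bound the first term let $u=T^{-1}\int_0^TU_s\phi\,\d s$, so that $D_Yu=T^{-1}(U_T\phi-\phi)$. Choose a real $\xi\in C_{\rm c}^\infty((0,\infty))$ with $\xi=1$ on $\supp\theta$, and let $\xi_t=\xi(m/t)$. Since $[\xi_tv]\le Ct^{-1/2}\|v\|_{\vH^1}$, the bound \eqref{eq:almost} gives
\[
\|\xi_t(H-E)u\|_{\vH^{-1}}=o(t^{-1/2}).
\]
Moreover $[H,\xi_t]u=-t^{-1}\xi'(m/t)D_Yu+O(t^{-2})u$ on $\supp\xi_t$. As $U_T$ is unitary and moves supports by at most $CT$,
\[
\|[H,\xi_t]u\|\le CT^{-1}t^{-1/2}+O(t^{-3/2})\quad\text{for large }t,
\]
with $C$ independent of $T$. Now \eqref{eq:hardy2} yields $\|\xi_tu\|\le CT^{-1}t^{1/2}+o(t^{1/2})$. The first term on the right of \eqref{eq:taylor} equals $t^{-1}\inp{\phi,\theta(m/t)\xi_tu}$, so its modulus is at most $C/T+o(1)$. Since $T$ is arbitrary, $p_t(0)$ converges to a limit which does not depend on $\theta$. This is \eqref{eq:ellm}.

\Step{Step III} We vary $m$. Let $\mu_t$ be the image of the measure $t^{-1}|\phi|^2\d x$ under $x\mapsto x/t$. These measures are locally uniformly bounded. Let $\mu$ be any vague limit point as $t\to\infty$. Then $\mu(\{|x|<r\})\le Cr$, and in particular $\mu(\{0\})=0$.

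Fix $h\in\vC$ and put $n_\tau=|x|(1+\tau h)$ for small $|\tau|$. We use \eqref{eq:ellm} for a sequence of functions $m$ which converge to $n_\tau$ as in Lemma \ref{lem:yafaev}. This gives
\[
\int\theta(n_\tau)\,\d\mu=l(\tau)\int_0^\infty\theta ,
\]
where $l(\tau)=\lim\ell_m$ depends neither on $\theta$ nor on $\mu$. Since $\mu(\{0\})=0$, the identity extends to $\theta(r)=\int_r^\infty k(s)s^{-1}\d s$ with $k\in C_{\rm c}^\infty((0,\infty))$. For this function $\int_0^\infty\theta=\int k$. The left side is differentiable in $\tau$, and at $\tau=0$ we find
\[
\int k(|x|)h(\hat x)\,\d\mu=-l'(0)\int k .
\]
As $\vC$ is dense, $\mu=\d r\otimes\nu_\phi$ in polar coordinates, for a finite measure $\nu_\phi$ which is the same for all limit points. Hence $\mu_t\to\d r\otimes\nu_\phi$ vaguely. For $h\in C(\bS)$ the function $1_1h(\hat x)$ is continuous outside a null set of this measure, and the theorem follows.
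\end{proof}

\section{Proof of Theorem \ref{thm:range}}

Steps I--III establish the limiting absorption principle in the form we need. For power decay and $\Pi=0$ it is known, see \cite{JP,AIIS}. The use of a monotone function of $M$ in Step III follows \cite{GIS,IS2}. The inequality in Step IV is of the kind used by Kiselev and Last \cite{KL} to bound spectral measures from below. The closed range argument is modelled on the one-body theory \cite{AH,Ho}.

We take $m$ as in the proof of Proposition \ref{prop:main} and keep the notation of Section \ref{sec:limit}.

\begin{proof}[Proof of Theorem \ref{thm:range}]
We saw after Lemma \ref{lem:hardy} that $\Ran\Pi$ has finite dimension.

\Step{Step I} We show that $\Ran\Pi\subset B$. Let $\phi\in\Ran\Pi$ and $J(t)=\int_{|x|>t}e(\phi)$. Let $R\to\infty$ in \eqref{eq:radial}, along good radii with $S_\phi(R)\to0$. This gives
\[
\int_{t\le m\le2t}|\nabla m\cdot\nabla\phi|^2\le Ctw(t)J(t/4).
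\]
For large $t$ we apply \eqref{eq:hardy2} to $(1-\chi(m/t))\phi$ and obtain
\[
J(2t)\le C\big(tw(t)+t^{-2}\big)J(t/4).
\]
The factor on the right tends to zero. So $J$ decays faster than any power, and $\phi\in B$.

\Step{Step II} Let $f\in B$, $\Pi f=0$, $0<|\epsilon|\le1$ and $u=(H-E-\i\epsilon)^{-1}f$. We show that
\begin{equation}\label{eq:lap}
\|u\|_*:=\|e(u)^{1/2}\|_{B^*}\le C\|f\|_B .
\end{equation}
We have $\|\epsilon u\|\le\|f\|$. The imaginary and real parts of $\inp{u,f}$ give $|\epsilon|\|u\|_{\vH^1}^2\le C|\inp{u,f}|\le C\|f\|_B\|u\|_*$. Apply Proposition \ref{prop:main} with $(H-E)u=f+\i\epsilon u$, along good radii with $S_u(R)\to0$. The result is
\begin{equation}\label{eq:lap2}
I_u(t)\le C\|1_Lu\|^2+Ct\|f\|_B\big(\|f\|_B+\|u\|_*\big),\qquad t\ge1.
\end{equation}
Suppose \eqref{eq:lap} fails. Then there are $\epsilon_k,f_k,u_k$ as above with $\|u_k\|_*=1$ and $\|f_k\|_B\to0$. By \eqref{eq:lap2}, $\liminf\|1_Lu_k\|>0$. A subsequence converges weakly in $\vH^1_\loc$, and strongly in $L^2$ on bounded sets, to a solution $u\ne0$ of $(H-E)u=0$. By \eqref{eq:lap2} the function $I_u$ is bounded, so $u\in\Ran\Pi$. But $u_k\perp\Ran\Pi$, and the convergence is weak-star in $B^*$. So $u\perp\Ran\Pi$ by Step I, a contradiction.

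\Step{Step III} We show that $\inp{\tilde f,(H-E-\i\epsilon)^{-1}f}$ converges as $\epsilon\downarrow0$ for all $f,\tilde f\in B\cap\ker\Pi$. This closed subspace of $B$ has finite codimension, so its elements of bounded support are dense in it. By \eqref{eq:lap} we may thus assume that $f$ and $\tilde f$ have bounded support. Put
\[
u=(H-E-\i\epsilon)^{-1}f,\qquad\tilde u=(H-E+\i\tilde\epsilon)^{-1}\tilde f,\qquad0<\epsilon,\tilde\epsilon\le1 .
\]
The error bounds below refer to $t\to\infty$. By \eqref{eq:lap} they are uniform in $\epsilon$ and $\tilde\epsilon$.

Let $\bar\chi=1-\chi$ and $\theta=(\bar\chi^2)'$. As $\theta\ge0$ is smooth with compact support, $\theta^{1/2}$ is Lipschitz. The functions $u_t=t^{-1/2}\theta^{1/2}(m/t)u$ are bounded in $\vH^1\subset\vD(M)$, and so are the functions $\tilde u_t$ defined in the same way. With $M_\pm=\max\{\pm M,0\}$, we claim that
\begin{equation}\label{eq:outgoing}
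\inp{u_t,M_-u_t}=o(1),\qquad\inp{\tilde u_t,M_+\tilde u_t}=o(1).
\end{equation}
Complex conjugation commutes with $H$ and reverses the sign of $M$. So it suffices to prove the first relation.

Take a real even $k_0\in C_{\rm c}^\infty(\R)$ such that $\gamma(b)=\int k_0(s)\e^{\i sb}\d s$ obeys $\int\gamma^2=1$. Let $k=k_0*k_0$ and
\begin{equation}\label{eq:F}
F(b)=-\int_b^\infty\gamma^2=F(0)+\int k(s)\,\frac{\e^{\i sb}-1}{\i s}\,\d s .
\end{equation}
Put $v=\bar\chi(m/t)u\in\vD(H)$. Then $\|v\|_w=o(1)$ by \eqref{eq:dyadic}. Integrate \eqref{eq:flow}, with $v_1=v_2=v$, against $k(s)/s$. Using \eqref{eq:inv} twice we get
\begin{equation}\label{eq:garding}
\begin{split}
2\Im\inp{F(M)v,(H-E)v}&=\int k(s)\,q(v,U_sv)\,\d s+O(\|v\|_w^2)\\
&=q\big(\gamma(M)v,\gamma(M)v\big)+O(\|v\|_w^2)\ge-o(1).
\end{split}
\end{equation}
For large $t$ we have
\[
(H-E)v=\i\epsilon v-\i t^{-1}\bar\chi'(m/t)Mu+O(t^{-2})1_{\{t\le m\le2t\}}u .
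\]
The first term contributes $2\epsilon\inp{F(M)v,v}\le0$ to the left side of \eqref{eq:garding}. By \eqref{eq:F}, the bounded operator $F(M)$ enlarges supports by a bounded distance, and $\|[F(M),g]\|\le C\|\nabla g\|_\infty$ for bounded Lipschitz functions $g$. In the contribution of the other two terms we may therefore replace $u$ by $\chi(m/3t)u$, whose $\vH^1$-norm is $O(t^{1/2})$. Functions of $m/t$ can then be commuted through $F(M)$ and $M$ at a total cost $O(t^{-1})$. Since $2\bar\chi\bar\chi'=\theta$, this contribution is $-\inp{u_t,MF(M)u_t}+O(t^{-1})$. We conclude that
\[
\inp{u_t,MF(M)u_t}\le o(1).
\]
The same holds with $F(T\,\cdot)$ in place of $F$, for every $T\ge1$. Since $|bF(Tb)-\max\{-b,0\}|\le C/T$, the claim \eqref{eq:outgoing} follows.

Writing $M=M_+-M_-$ and using the Cauchy--Schwarz inequality, we deduce $\inp{\tilde u_t,Mu_t}=o(1)$. Green's formula \eqref{eq:green} now gives
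\[
|\inp{\tilde u,f}-\inp{\tilde f,u}|\le o(1)+C(\epsilon+\tilde\epsilon)t .
\]
Here $\inp{\tilde u,f}=\inp{\tilde f,(H-E-\i\tilde\epsilon)^{-1}f}$. Choosing first $t$ large and then $\epsilon,\tilde\epsilon$ small proves the Cauchy criterion.

By taking adjoints, the limits exist from the lower half-plane as well. In view of \eqref{eq:lap} and Step I, the operator $\delta_E:B\to B^*$ is well defined and bounded, and $\inp{f,\delta_Ef}\ge0$. Its range lies in
\[
\vE_\perp=\{\phi\in\vE\,|\,\inp{\phi,f}=0\text{ for all }f\in\Ran\Pi\}.
\]
This space is closed in $B^*$ by \eqref{eq:cacc}, and $\vE=\Ran\Pi\oplus\vE_\perp$.

\Step{Step IV} We show that $\delta_E(B)=\vE_\perp$. Let $\phi\in\vE_\perp$ and $f\in B\cap\ker\Pi$, and put $\phi_t=\chi(|x|/t)\phi$ and $z=E+\i/t$. By \eqref{eq:cacc} and the resolvent identity,
\[
\|(H-\bar z)\phi_t\|^2\le Ct^{-2}\|1_{3t}\phi\|^2,\qquad\|(H-z)^{-1}f\|^2=t\Im\inp{f,(H-z)^{-1}f}.
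\]
We insert these bounds in $\inp{\phi_t,f}=\inp{(H-\bar z)\phi_t,(H-z)^{-1}f}$ and let $t\to\infty$. This gives
\begin{equation}\label{eq:key}
|\inp{\phi,f}|^2\le C\,\ell(\phi)\,\inp{f,\delta_Ef}.
\end{equation}
Neither side changes if an element of $\Ran\Pi$ is added to $f$. So \eqref{eq:key} holds for all $f\in B$.

Let $\vK$ be the Hilbert space obtained from $B$ and the form $\inp{f,\delta_Ef}$, by factoring out the null space and completing. The canonical map $\Gamma:B\to\vK$ is bounded with dense range, and $\Gamma^*\Gamma=\delta_E$. Since $\vE_\perp$ is closed, $\Ran\Gamma^*\subset\vE_\perp$. The reverse inclusion follows from \eqref{eq:key} and the Riesz representation theorem. Thus $\Gamma^*$ has closed range. By the closed range theorem so has $\Gamma$, which is therefore onto. Consequently $\delta_E(B)=\Gamma^*(\vK)=\vE_\perp$.

Finally $\ell$ is a limit of non-negative quadratic forms, and $\ell(\phi)\le\|\phi\|_{B^*}^2$. On $\vE_\perp$ the bound \eqref{eq:key} gives $\|\phi\|_{B^*}^2\le C\ell(\phi)$. This proves the last assertion.
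\end{proof}

\appendix

\section{Convex functions and the Mourre estimate}\label{app:convex}

The function $W$ is that of Graf \cite{Gr}, in the form used in \cite{DG}. The estimate \eqref{eq:mourre} is proved by the induction of Froese and Herbst \cite{FH}; for hard cores see \cite{IS1}. The function $m$ is obtained by Yafaev's averaging of maxima \cite{Ya}. Both constructions use that for some $C_0$
\begin{equation}\label{eq:join}
|x^{a\vee b}|^2\le C_0\big(|x^a|^2+|x^b|^2\big).
\end{equation}
This holds because the right side is positive definite on $\bX^{a\vee b}=\bX^a+\bX^b$.

\begin{proof}[Proof of Lemma \ref{lem:graf}]
We first construct $W$ and then prove \eqref{eq:mourre}.

\Step{Step I} Fix $K>5C_0+1$, and put $\sigma_a=K^{\dim\bX^a}$ and $g=\frac12\max_a(\sigma_a-|x^a|^2)$. Then $g$ is bounded, and $\frac12|x|^2+g=\frac12\max_a(\sigma_a+|x_a|^2)$ is convex. If $a$ attains the maximum at $x$, comparison with $a_{\min}$ gives $|x^a|^2\le\sigma_a$. If moreover $|x^b|\le2$, then $b\subset a$. Otherwise \eqref{eq:join} would give
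\[
\sigma_{a\vee b}-|x^{a\vee b}|^2\ge K\sigma_a-C_0(\sigma_a+4)>\sigma_a .
\]
Hence $\frac12|x|^2+g$ does not depend on $x^b$ in the region $|x^b|\le2$.

Let $\varphi$ be a smooth even probability density supported in the unit ball, and for $\rho\ge r_0$ put
\[
W(x)=\tfrac12|x|^2+\rho^2(\varphi*g)(x/\rho).
\]
Up to a constant this is a rescaled mollification of $\frac12|x|^2+g$. So $W$ is convex, and $\nabla^bW=0$ for $|x^b|\le\rho$. Uniformly in $\rho$ we have $|W''|\le C$ and $|\nabla\Delta W|\le C/\rho$, and therefore $|\nabla^bW|\le C|x^b|$. It follows that
\[
|r_{\nabla W}(u)|\le C\big(\rho^{-1}+\sup_{t\ge\rho}tw(t)\big)e(u)\le\kappa e(u)
\]
for a large $\rho$, which we fix.

Let $W^a$ be the function on $\bX^a$ built in the same way from the $b\subset a$ and the marginal of $\varphi$ on $\bX^a$. Where $|x^b|$ is large for all $b\not\subset a$, only indices contained in $a$ can attain the maximum. There
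\begin{equation}\label{eq:split}
W''=(W^a)''\oplus1\quad\text{on }\bX^a\oplus\bX_a .
\end{equation}

\Step{Step II} Put $G(v)=\inp{\nabla v,W''\nabla v}\ge0$, and define $G^a$ likewise on $\bX^a$. We show that for all $\lambda\in\R$ and $\eta>0$ there are $C,L$ such that
\begin{equation}\label{eq:ind}
G(v)\ge(2d(\lambda)-\eta)\|v\|^2-C\|(H-\lambda)v\|^2-C\|1_Lv\|^2,\qquad v\in\vD(H).
\end{equation}
This implies \eqref{eq:mourre}. By induction we may assume the corresponding statement for each $H^a$ with $a\ne a_{\min},a_{\max}$.

We claim that for $a\ne a_{\max}$, $\mu\in\R$ and $\eta>0$ there is $C$ such that
\begin{equation}\label{eq:sub}
G^a(v)\ge(2d(\mu)-\eta)\|v\|^2-C\|(H^a-\mu)v\|^2,\qquad v\in\vD(H^a).
\end{equation}
For $a=a_{\min}$, where $G^a=0$, this follows from $d(\mu)\le|\mu|$. It is trivial if $d(\mu)=0$. In the remaining case $\mu$ is not an eigenvalue of $H^a$. Compactness of $1_L$ on the form domain then gives $\|1_Lv\|\le\eta'\|v\|+C_{\eta'}\|(H^a-\mu)v\|$ for every $\eta'>0$. The thresholds of $H^a$ belong to $\vT$, so \eqref{eq:sub} follows from the induction hypothesis. Since $d$ is continuous and $\eta$ is arbitrary, a covering argument makes $C$ uniform for $\mu$ in a compact set.

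Let $H_a=H^a-\frac12\Delta_{x_a}$ on $L^2(\Omega^a+\bX_a)$, and let $G_a$ be the form associated with the right side of \eqref{eq:split}. Take the Fourier transform in $x_a$, with dual variable $\xi$. For $|\xi|^2\le2d(\lambda)$ use \eqref{eq:sub} with $\mu=\lambda-|\xi|^2/2$, noting that $2d(\mu)+|\xi|^2\ge2d(\lambda)$. For the other $\xi$ use $G^a\ge0$. We obtain
\begin{equation}\label{eq:cluster}
G_a(v)\ge(2d(\lambda)-\eta)\|v\|^2-C\|(H_a-\lambda)v\|^2,\qquad v\in\vD(H_a).
\end{equation}

The open cones $\{x^b\ne0\text{ for all }b\not\subset a\}$, $a\ne a_{\max}$, cover $\bX\setminus\{0\}$. Hence there are real smooth $j_a$ with bounded derivatives such that $\sum_aj_a^2=1$, the function $j_{a_{\max}}$ has compact support, and $|x^b|\ge1$ on $\supp j_a$ for $b\not\subset a$. Let $v\in\vD(H)$ and $v_a=j_a(x/l)v$. For large $l$ and $a\ne a_{\max}$, the sets $\Omega$ and $\Omega^a+\bX_a$ agree near $\supp j_a(\cdot/l)$, and \eqref{eq:split} holds there. Thus $v_a\in\vD(H_a)$ and $G(v_a)=G_a(v_a)$. As $l\to\infty$,
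\[
\|(H_a-\lambda)v_a\|\le\|(H-\lambda)v\|+o(1)\|v\|_{\vH^1},\qquad
G(v)=\sum_{a\in\vA}G(v_a)+o(1)\|v\|_{\vH^1}^2 .
\]
Now sum \eqref{eq:cluster} over $a\neq a_{\max}$, and use $G(v_{a_{\max}})\ge0$ and $\|v\|_{\vH^1}\le C(\|v\|+\|(H-\lambda)v\|)$. For large $l$ this gives \eqref{eq:ind} with $2\eta$ in place of $\eta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:yafaev}]
Let $\omega\in\bS$. For small $\epsilon$ the function $\chi(|\hat x-\omega|^2/\epsilon)$ vanishes near $\bX_a\setminus\{0\}$ if $\omega\notin\bX_a$, and it is even in $x^a$ if $\omega\in\bX_a$. So it belongs to $\vC$. Hence $\vC$ separates points, and it is dense by the Stone--Weierstrass theorem.

The Hessian of $|x|$ is positive definite on $x^\perp$, and the Hessians of $|x|$ and $|x|h$ annihilate $x$. So $n$ is convex and comparable with $|x|$ for small $|\tau|$. For $x\in\bS$ we have $\frac12|x^a|^2\le|x|-|x_a|\le|x^a|^2$. By the definition of $\vC$ and Taylor's formula, the values of $|x|h$ at $x$ and $x_a$ differ by $O(|x^a|^2)$. So for small $|\tau|$ the quantity
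\[
\vartheta_a(x)=1-n(x_a)/n(x)
\]
is comparable with $|x^a|^2/|x|^2$. By \eqref{eq:join}, $\vartheta_{a\vee b}\le C_2(\vartheta_a+\vartheta_b)$ for some $C_2$.

Fix $K>6C_2+2$, and put $\epsilon_a=\epsilon K^{\dim\bX^a}$, with $\epsilon>0$ so small that $2\epsilon_a\le\eta$ for all $a$. Let $\sigma_a$ be independent random variables with smooth densities supported in $(\epsilon_a,2\epsilon_a)$, and define
\[
m(x)=\mathbb E\max_a\,(1+\sigma_a)\,n(x_a).
\]
This function is convex and homogeneous, and $n\le m\le(1+\eta)n$. Moreover
\[
m(x)=\int_0^\infty\Big(1-\prod_aF_a\big(n(x_a)/s\big)\Big)\d s,\qquad F_a(y)=\mathbb P\big((1+\sigma_a)y\le1\big).
\]
Each $F_a$ is smooth, equal to $1$ on $[0,\frac12]$ and equal to $0$ on $[1,\infty)$. The integrand is thus smooth for $s>0$, equal to $1$ for $s\le n(x)$ and equal to $0$ for $s\ge2n(x)$. So $m$ is smooth away from $0$.

If $a$ attains the maximum at $x\ne0$, then $(1+\sigma_a)(1-\vartheta_a)\ge1$, and so $\vartheta_a\le2\epsilon_a$. Suppose also that $\vartheta_b\le\epsilon$ and $b\not\subset a$. Then $\vartheta_{a\vee b}\le3C_2\epsilon_a$, and
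\[
(1+\sigma_{a\vee b})(1-\vartheta_{a\vee b})\ge1+(K-6C_2)\epsilon_a>1+\sigma_a,
\]
which is a contradiction. So where $\vartheta_b\le\epsilon$, only indices $a\supset b$ attain the maximum, and $m$ depends on $x_b$ alone.
\end{proof}

\section{Sharpness}\label{app:ex}

In these examples $\bX=\Omega=\R$ and $\vA=\{a_{\min},a_{\max}\}$, so that $\vT=\{0\}$.

\Step{Integrability of $w$} Let $w>0$ be non-increasing and not integrable. We use a potential of Wigner--von Neumann type. Put
\[
\alpha_k=\tfrac14\min\{w(k\pi),1/k\},\qquad\alpha(x)=\alpha_k\ \text{ for }(k-1)\pi\le x<k\pi,\quad k\ge1.
\]
By Cauchy's condensation test, $\sum\alpha_k=\infty$. For $x\ge0$ let
\[
A(x)=\exp\Big(-\int_0^x\alpha(y)\sin^2y\,\d y\Big),\quad\phi=A\sin x,\quad V=-\alpha\sin2x+\tfrac12\alpha^2\sin^4x .
\]
Extend $\phi$ as an odd function and $V$ as an even function. Then $|V(x)|\le w(|x|)$ and $-\frac12\phi''+V\phi=\frac12\phi$. We have $A(k\pi)^2=\exp(-\pi\sum_{j\le k}\alpha_j)$, which tends to zero but is at least $ck^{-\pi/4}$. So $S_\phi(R)\to0$ and $\phi\in B_0^*$, while $\phi\notin L^2$. Thus Theorem \ref{thm:rellich} holds for the class of potentials defined by a given non-increasing $w$ if and only if \eqref{eq:dini} holds.

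\Step{Thresholds} The function $\phi=\inp x^{-1/2}$ solves $H\phi=0$ for the smooth potential $V=\phi''/(2\phi)=O(\inp x^{-2})$. Here $S_\phi(R)=O(1/R)$, but $\phi\notin L^2$.

\Step{Cauchy data} For $V=0$, $E=\frac12$ and $\phi=\sin x$, each of the two terms in $S_\phi$ has essential lower limit zero. Their sum is constant, so the order of the lower bound cannot be improved either.

\end{document}
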